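\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\len}{\operatorname{len}}

\title{A Polynomial Berry--Esseen Bound for Planar Minimum Perfect Matching by Counting Alternating Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $H_n$ be the length of a shortest perfect matching of $n$ independent uniform points in the unit square. We show that there are constants $\beta,\sigma,c>0$ and $\gamma\in\R$ such that
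\begin{align*}
\sup_t\bigl|\P(H_n\le\beta\sqrt n+\gamma+\sigma t)-\Phi(t)\bigr|=O(n^{-c}).
\end{align*}
The mean of $H_n-\beta\sqrt n$ and the variance also converge at polynomial rates. The main step is geometric: two optimal matchings of the same Poisson points, under arbitrary boundary conditions, differ along at most about $R^{1-\kappa}$ paths across an annulus of size $R$. As a result, the interaction between the two sides of the annulus is smaller than its perimeter by a power of $R$.
\end{abstract}

\section{Introduction}
In a random Euclidean optimization problem, one scatters points in a domain and looks for the shortest tour, tree or matching on them. The law of large numbers for the optimal length is proved by cutting the domain into pieces, solving each piece separately, and repairing the solution along the cuts \cite{Yukich1998}.

For fluctuations in the plane, this method is exactly borderline. At unit density, the repair around a square of side $R$ costs an amount of order $R$, and the optimal length inside the square also fluctuates on the scale $R$. Arguments in the style of Aizenman and Wehr \cite{AW} can break such a tie, but the gain decays very slowly. A power saving calls for information about how the optimizer itself responds to distant changes.

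This paper obtains that information for minimum perfect matching. It leads to a central limit theorem with a polynomial rate, centered at a two-term expansion of the mean.

\subsection{Model and main result}
For even $n$, let $H_n$ be the least total Euclidean length of a perfect matching of $n$ independent uniform points in $[0,1]^2$. Write $\Phi$ for the standard normal distribution function.

\begin{theorem}\label{thm:main}
There are constants $\beta,\sigma,c,C>0$ and $\gamma\in\R$ such that, for every even $n\ge2$,
\begin{align*}
\sup_{t\in\R}\bigl|\P(H_n\le\beta\sqrt n+\gamma+\sigma t)-\Phi(t)\bigr|&\le Cn^{-c},\\
\bigl|\E H_n-\beta\sqrt n-\gamma\bigr|+\bigl|\Var(H_n)-\sigma^2\bigr|&\le Cn^{-c}.
\end{align*}
\end{theorem}

To state the geometric result behind it, let $\eta$ be a Poisson process of intensity one in $\R^2$. Let $S$ be a closed square of any orientation, and write $\lambda S$ for its dilation by $\lambda$ about its center. We identify an edge of a matching with the segment between its endpoints. For $\ell\ge1$, a matching $M$ of some of the points of $\eta$ is \emph{$\ell$-admissible for $S$} if
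\begin{enumerate}[(i)]
\item each edge of $M$ meets $S$ and has length at most $\ell$;
\item $M$ covers all points of $\eta\cap S$, with at most one exception;
\item $M$ is a shortest perfect matching of the points that it covers.
\end{enumerate}
This describes what an optimal matching with short edges can look like in $S$ when the points far from $S$ are chosen adversarially. The family of admissible matchings depends only on the points within distance $\ell$ of $S$. If $S'\subset S$, the edges of $M$ that meet $S'$ form an admissible matching for $S'$.

The symmetric difference of two matchings $M,M'$ consists of alternating paths and cycles. An \emph{arc} of $(M,M')$ is a subinterval of one of these polygonal curves; it may begin or end inside an edge. Arcs are \emph{disjoint} if they lie on different components or their parameter intervals have disjoint interiors. Let $W_\ell(S)$ be the largest number of disjoint arcs from $S$ to $\partial(2S)$, over all pairs of matchings that are $\ell$-admissible for $2S$.

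\begin{theorem}\label{thm:arcs}
There are universal constants $\kappa\in(0,1/100)$ and $C<\infty$ such that, for every $\ell\ge1$ and every square $S$ of side $R\ge1$,
\begin{align*}
\E W_\ell(S)\le C\ell^3R^{1-\kappa}.
\end{align*}
\end{theorem}

For fixed $\ell$, the trivial bound is of order $R$. In the application, $\ell$ is a power of $\log R$.

The exponents $\kappa$ and $c$ given by the proof are very small, and we do not expect them to be sharp. The proof also uses planarity in an essential way, so we leave the following statement open.

\begin{conjecture}
For uniform points in $[0,1]^d$ with $d\ge3$, the standardized minimum matching length is within Kolmogorov distance $O(n^{-c_d})$ of a standard normal variable, for some $c_d>0$.
\end{conjecture}

\subsection{Related work}
The convergence $H_n/\sqrt n\to\beta>0$ is classical; see \cite{Rhee1993,Yukich1998}. Rhee \cite{Rhee1994} proved $\Var(H_n)=O((\log n)^2)$ by dyadic subdivision. Feng \cite{Feng} removed the logarithm, and proved the bound $O(n^{1-2/d})$ in every dimension $d\ge2$. His proof handles the parities of the cell counts by moving them along a path of cells. We borrow that encoding in Appendix~\ref{app:parity}.

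The central limit theorem for matching was listed as open in \cite{ChatterjeeSurvey}. In the plane it was recently proved by Su \cite{Su}, whose result also covers the traveling salesman problem and nonuniform samples. Su shows that $H_n-\E H_n$ has a nondegenerate normal limit and that the variance converges. The input is a bound of perimeter order on a second difference of the cost, and the resulting multiscale estimate decays only like the inverse logarithm of the number of scales. Similarly slow rates appear in the general quantitative Aizenman--Wehr theorem of Dario, Harel and Peled \cite{DHP}. We use the same second difference and the same approximation by independent blocks as Su, but we prove that the second difference is polynomially smaller than the perimeter. This gives both the rate and the constant $\gamma$.

Several ideas in the proof of Theorem~\ref{thm:arcs} have precedents. Aizenman and Burchard \cite{AB} showed that random curves are long if straight runs are unlikely. Ding and Xia \cite{DX} and Aizenman, Harel and Peled \cite{AHP} applied this principle to disagreement paths in the random field Ising model, where monotonicity is available. Newman and Stein \cite{NS} excluded multiple domain walls between translation-covariant ground states of the planar spin glass, by a qualitative argument. Our Lemma~\ref{lem:width} is in the spirit of the perturbation method of Chatterjee and Ray \cite{CR}. The contraction of tight cuts in Lemma~\ref{lem:grid} is a standard operation from \cite{ELP}.

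\subsection{Proof strategy}
Suppose that one pair of optimal matchings differs along $k$ paths crossing a square of side $s$ horizontally, and another pair differs along $k$ paths crossing it vertically. The four matchings then contain a grid with about $k^2$ cells. We show that they can be recombined in order $k^2$ independent directions, at an extra cost of little more than the perimeter. If $k$ is close to $s$, this freedom would allow a small random displacement of the points to lower the expected optimal length. That is impossible, since the displacement preserves the law of the points. So the two bundles rarely coexist, and by rotation invariance each has probability at most $2/3$.

A large bundle of nearly straight paths must cross many squares in a row, and these squares are independent. Such bundles are therefore unlikely, and paths bend at every scale. A path that bends uses more than its share of the shorter arcs. Thus the number of long arcs, divided by the scale, loses a constant factor at each step. This gives Theorem~\ref{thm:arcs}.

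Next, change the points on both sides of a curve of length $r$. If only $N$ alternating paths connect the two changes, we can separate the changes by cutting those paths. This leaves $N$ parity defects on the curve. Joining the defects along the curve would cost $r$ again. However, the surrounding points absorb any $N$ defects at a cost of about $\sqrt{rN}$. In summary,
\begin{align*}
\text{no crossing bundles}\;\longrightarrow\;N\le r^{1-c}\;\longrightarrow\;\text{interaction}\le r^{1-c}\;\longrightarrow\;\text{independent blocks}.
\end{align*}

Section~\ref{sec:arcs} proves Theorem~\ref{thm:arcs}, and Section~\ref{sec:clt} deduces Theorem~\ref{thm:main}. Appendix~\ref{app:parity} contains the estimate on parity defects, and Appendix~\ref{app:moments} contains elementary moment bounds. Throughout, $c$ and $C$ are positive universal constants that may change from line to line.

\section{A crossing bound for alternating paths}\label{sec:arcs}

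\subsection{Configurations and joins}
For a finite multiset $\omega\subset\R^2$ of even size, let $H(\omega)$ be its minimum perfect matching length. If the size is odd, one point is left unmatched; equivalently, $H(\omega)=\min_zH(\omega+z)$. We call $\omega$ even or odd according to its size.

For a finite family $J$ of segments, let $\len(J)$ be its total length, and let $\partial J$ be the set of points that are endpoints of an odd number of its segments. By the triangle inequality, for even $\omega$,
\begin{align}\label{eq:join}
H(\omega)=\min\{\len(J):\partial J=\omega\bmod2\}.
\end{align}
We therefore add configurations modulo two. It follows that
\begin{align}\label{eq:subadd}
|H(\omega+\omega')-H(\omega)|\le H(\omega')\qquad\text{whenever $\omega'$ is even}.
\end{align}
Applying a $1$-Lipschitz map to $\omega$ cannot increase $H(\omega)$. An even configuration on the boundary of a square of side $s$ has $H\le4s$.

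We use two facts about a finite multigraph $G$ with a perfect matching \cite{Edmonds}, \cite[Chapters 25--26]{Schrijver}. First, the convex hull $\mathcal P(G)$ of its perfect matchings consists of the nonnegative edge weights with total one at each vertex and total at least one across each odd vertex set. Second, the dual of the corresponding linear program has an optimal solution supported on a laminar family of odd sets, meaning that any two of the sets are nested or disjoint.

\subsection{Horizontal and vertical bundles}
For a square $S$, let $\varphi_1(S)$ be the largest number of disjoint arcs that lie in $S$ and join a given pair of opposite sides, over all pairs of matchings $\ell$-admissible for $2S$. Define $\varphi_2(S)$ using the other pair of sides.

\begin{proposition}\label{prop:bundle}
There is a universal $s_0$ such that, if $S$ has side $s\ge\max\{s_0,\ell^{100}\}$, then
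\begin{align*}
\P\bigl(\varphi_1(S)\ge s^{0.99}\bigr)\le\frac23.
\end{align*}
\end{proposition}

The proof uses three lemmas. Let $X$ be $\eta\cap2S$, with a fixed corner of $2S$ added if the number of points is odd. For a perfect matching $M$ of $X$, let $u_x(M)$ be the unit vector from $x$ toward its partner. Let $g_x$, $x\in\eta\cap2S$, be independent standard Gaussian vectors in $\R^2$, and put $g_x=0$ at the corner. For $t>0$, define
\begin{align*}
\Psi(t):=\E_g\max_M\Bigl\{t\sum_{x\in X}\langle g_x,u_x(M)\rangle-\bigl(\len(M)-H(X)\bigr)\Bigr\},
\end{align*}
where $\E_g$ averages over the Gaussian vectors only. Taking $M$ optimal shows that $\Psi(t)\ge0$.

\begin{lemma}[Near-optimal matchings have small width]\label{lem:width}
For $s\ge1$, we have $\E\Psi(t)\le Ct^2s^2$.
\end{lemma}
\begin{proof}
Move each $x$ to $x+tg_x$, and fold the plane onto $2S$ by reflections in its sides. The resulting configuration $X'$ has the same law as $X$, because a reflected Gaussian step preserves the uniform law on a square. Folding is $1$-Lipschitz, and
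\begin{align*}
|v+w|\le|v|+\frac{\langle v,w\rangle}{|v|}+\frac{|w|^2}{2|v|}\qquad(v\ne0).
\end{align*}
Let $d_x$ be the distance from $x$ to the rest of $X$. Then, for every $M$,
\begin{align*}
H(X')\le\len(M)-t\sum_x\langle g_x,u_x(M)\rangle+t^2\sum_x\frac{|g_x|^2}{d_x}.
\end{align*}
Rearrange, maximize over $M$, and use $\E H(X')=\E H(X)$. This gives $\E\Psi(t)\le2t^2\E\sum_xd_x^{-1}$. The last expectation is at most $Cs^2$, since $1/|v|$ is locally integrable in the plane.
\end{proof}

\begin{lemma}[A grid gives many directions]\label{lem:grid}
Let $M_1,\dots,M_4$ be perfect matchings of a finite set, let $G$ be their union, and let $\bar x\in\mathcal P(G)$ be their average. Let $h_1,\dots,h_k$ be edge-disjoint connected subgraphs of $M_1\cup M_2$, each with at least one edge. Let $v_1,\dots,v_k$ be such subgraphs of $M_3\cup M_4$. Suppose that at most $k^2/100$ of the pairs $(h_i,v_j)$ have no common vertex.

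If $k$ is large enough, there are a set $E$ of edges of these subgraphs and a subspace $Y\subset\R^E$ of dimension at least $k^2/20$ with the following property. Every $y\in Y$ with $\|y\|_\infty\le1/12$ extends to a vector $\hat y$ on all edges of $G$ such that $\bar x\pm\hat y\in\mathcal P(G)$.
\end{lemma}
\begin{proof}
Call the $h_i$ and $v_j$ \emph{walls}, and say that two walls meet if they share a vertex. Discard each wall that misses more than $k/10$ walls of the other family. At most $k/10$ walls of each family are discarded. Each remaining wall meets at least $0.8k$ remaining walls of the other family. Hence the bipartite graph recording these meetings stays connected after any four walls are deleted.

\medskip\noindent\emph{Contracting tight cuts.}
Call an odd vertex set $B$ \emph{tight} if both $B$ and its complement have at least three vertices and each $M_i$ has exactly one edge leaving $B$. At most four walls contain an edge leaving a tight set. All the other walls lie on one and the same side, by the connectivity just noted. Passing to the complement if necessary, assume that they lie outside $B$.

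Contract $B$ to one vertex, deleting its internal edges and keeping parallel edges distinct. The $M_i$ become perfect matchings of the new graph. Each wall stays connected and keeps at least one edge, and walls that met still meet.

There is a linear lift from edge weights on the new graph to edge weights on the old one. For an edge $e$ leaving $B$, let $m_e$ be the average, over those $i$ with $e\in M_i$, of the part of $M_i$ inside $B$. The lift is $w\mapsto w+\sum_ew_em_e$. It preserves the weights of surviving edges, maps the average of the $M_i$ to their average, and maps perfect matchings to convex combinations of perfect matchings.

Repeat until the graph $G'$ has no tight set, and let $\bar x'$ be the average of the four matchings in $G'$. A perfect matching crosses an odd set an odd number of times. So every odd cut of $G'$ that is not the cut around a single vertex has $\bar x'$-weight at least $6/4$.

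Let $U=(V,E)$ be the union of the remaining walls in $G'$. Let $Y$ consist of the vectors in $\R^E$ with sum zero at every vertex, extended by zero to the other edges of $G'$. If $y\in Y$ and $\|y\|_\infty\le1/12$, then $\bar x'\pm y\ge\frac23\bar x'$, and so $\bar x'\pm y\in\mathcal P(G')$. Lifting gives the required $\hat y$.

\medskip\noindent\emph{Counting dimensions.}
Each wall is a path or a cycle, so the walls have at most $4k$ endpoints in total. Each vertex lies on at most two walls of each family. If $h_i$ meets $v_j$ and $h_i\ne v_j$, then some common vertex is an endpoint of one of them or has degree at least three in $U$. Otherwise both edges at every common vertex would be common, and connectivity would force $h_i=v_j$.

There are at least $0.72k^2-k\ge k^2/2$ such pairs, and each vertex serves at most four of them. Thus $U$ has at least $k^2/8-4k$ vertices of degree three or more, and at most $4k$ vertices of degree one. Therefore
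\begin{align*}
\dim Y\ge\#E-\#V=\frac12\sum_{x\in V}(\deg_Ux-2)\ge\frac{k^2}{16}-4k\ge\frac{k^2}{20}.
\end{align*}
\end{proof}

Walls may cross in the plane without sharing a vertex. The next lemma will show that this is rare. We write $|ab|$ for $|a-b|$.

\begin{lemma}[Crossings are expensive]\label{lem:cross}
There is a function $\rho\ge0$ on pairs of points of $X$ with two properties.
\begin{enumerate}[(i)]
\item For every perfect matching $M$ of $X$, we have $\sum_{e\in M}\rho(e)\le\len(M)-H(X)$.
\item Suppose that $ab$ and $cd$ cross and have length at most $\ell$, and that each endpoint is at distance at least $\theta>0$ from the line through the other segment. Then $\rho(ab)+\rho(cd)\ge\theta^2/(4\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Duality gives real numbers $p_x$, and weights $z_B\ge0$ on a laminar family of odd sets, such that $\sum_xp_x+\sum_Bz_B=H(X)$ and
\begin{align*}
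D(ab):=p_a+p_b+\sum_{B\text{ separates }a,b}z_B\le|ab|.
\end{align*}
Put $\rho(ab):=|ab|-D(ab)$. Every perfect matching crosses every odd set, which proves (i).

The sum over $B$ is a distance in a weighted tree. The four-point inequality for trees gives
\begin{align*}
D(ab)+D(cd)\le\max\{D(ac)+D(bd),\,D(ad)+D(bc)\}.
\end{align*}
By symmetry, assume that the first term is the larger. If $o$ is the crossing point, then
\begin{align*}
\rho(ab)+\rho(cd)\ge|ab|+|cd|-|ac|-|bd|\ge|ao|+|oc|-|ac|.
\end{align*}
With $\psi=\angle aoc$, we have
\begin{align*}
(|ao|+|oc|)^2-|ac|^2=2|ao||oc|(1+\cos\psi)\ge|ao||oc|\sin^2\psi\ge\theta^2.
\end{align*}
Dividing by $|ao|+|oc|+|ac|\le4\ell$ proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bundle}]
Increasing $\ell$ enlarges the family of admissible matchings, so we may assume that $s=\ell^{100}$. Set
\begin{align*}
\theta:=\ell^{-10},\qquad t:=\ell^{-15},\qquad k:=\lfloor s/(3\ell)\rfloor.
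\end{align*}
Call a triple in $\eta\cap2S$ \emph{flat} if it has diameter at most $2\ell$ and one of its points is within $\theta$ of the line through the other two. Call a quadruple flat if it has diameter at most $2\ell$ and contains a flat triple. The expected number of flat triples and quadruples is at most $Cs^2\ell^5\theta$. By Poisson tail bounds, Markov's inequality and Lemma~\ref{lem:width}, the following hold with probability tending to one as $s\to\infty$:
\begin{enumerate}[(a)]
\item every disc of radius $2\ell$ centered in $2S$ contains at most $\ell^3$ points of $\eta$;
\item there are at most $s^2\ell^{-4}=o(k^2)$ flat triples and quadruples;
\item $\Psi(t)\le s^2\ell^{-29}$.
\end{enumerate}
We show that, for large $s$, these properties rule out $\min\{\varphi_1(S),\varphi_2(S)\}\ge s/\ell=s^{0.99}$. Since $\varphi_1(S)$ and $\varphi_2(S)$ have the same law, the probability in the proposition is then at most $1/2+o(1)$.

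\medskip\noindent\emph{Four near-optimal matchings.}
Suppose that both bundles exist, and let $M$ be one of the four admissible matchings involved. Keep its edges with both ends in $2S$, and match the remaining points of $X$ optimally. All but at most one of these remaining points lie within $\ell$ of $\partial(2S)$. The same holds for the symmetric difference between $X$ and the vertex set of $M$. By (a), each of these two even sets has at most $Cs\ell^2$ points. Moving them to the boundary shows that each set has $H\le Cs\ell^3$. By admissibility and \eqref{eq:subadd}, we obtain perfect matchings $M_1,\dots,M_4$ of $X$ with
\begin{align}\label{eq:excess}
\len(M_i)\le H(X)+\tau,\qquad\tau:=Cs\ell^3.
\end{align}

\medskip\noindent\emph{The grid.}
Extend each crossing arc to whole edges. Within its bundle, it then shares an edge with at most two other extended arcs. We can therefore select edge-disjoint walls $h_1,\dots,h_k\subset M_1\cup M_2$ from the first bundle, and edge-disjoint walls $v_1,\dots,v_k\subset M_3\cup M_4$ from the second.

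Every $h_i$ intersects every $v_j$ in the plane. If they have no common vertex, an edge of one crosses an edge of the other, and different pairs $(i,j)$ give different pairs of edges. By (b), only $o(k^2)$ such crossings come from flat quadruples. By (a), each edge takes part in $O(\ell^3)$ crossings. Lemma~\ref{lem:cross} and \eqref{eq:excess} thus bound the number of other crossings by
\begin{align*}
C\ell^3\tau\cdot\frac{4\ell}{\theta^2}\le Cs\ell^{27}=o(k^2).
\end{align*}
So Lemma~\ref{lem:grid} applies. Let $G,\bar x,E,Y$ be as in that lemma.

Call a vertex $x\in X$ of a wall \emph{good} if it is covered by all four admissible matchings and belongs to no flat triple. The edges of $G$ at a good vertex have length at most $\ell$, and the unit vectors along two different ones differ by at least $\theta/\ell=\ell^{-11}$. Let $E_0$ be the set of edges in $E$ with two good endpoints. By (b), $\#(E\setminus E_0)=o(k^2)$. Hence the subspace $Y_0$ of vectors in $Y$ supported on $E_0$ has dimension at least $k^2/40$.

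\medskip\noindent\emph{The lower bound on $\Psi$.}
For perfect matchings $M,M'\subset G$,
\begin{align*}
\sum_{x\text{ good}}|u_x(M)-u_x(M')|^2\ge\ell^{-22}\,\#\bigl((M\triangle M')\cap E_0\bigr).
\end{align*}
The Sudakov--Fernique inequality says that, of two Gaussian vectors with the same mean, the one whose increments have larger variances has the larger expected maximum \cite{ChatterjeeSF}. With $\xi$ a standard Gaussian vector in $\R^{E_0}$, it gives
\begin{align}\label{eq:SF}
\Psi(t)\ge\E_\xi\max_{x\in\mathcal P(G)}\Bigl\{t\ell^{-11}\sum_{e\in E_0}\xi_ex_e-\bigl(\len(x)-H(X)\bigr)\Bigr\}.
\end{align}
Here $\len$ is extended linearly, so the maximum is attained at a matching.

Let $\Pi$ be the orthogonal projection onto $Y_0$, and take $y=\Pi\xi/(12\|\Pi\xi\|_\infty)$ and $x=\bar x+\hat y$. Since $\len(\bar x-\hat y)\ge H(X)$, \eqref{eq:excess} gives $\len(x)\le H(X)+2\tau$. By Cauchy--Schwarz,
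\begin{align*}
\E_\xi\langle\xi,y\rangle=\E_\xi\frac{|\Pi\xi|^2}{12\|\Pi\xi\|_\infty}\ge\frac{(\E_\xi|\Pi\xi|)^2}{12\,\E_\xi\|\Pi\xi\|_\infty}\ge\frac{ck^2}{\sqrt{\log s}}.
\end{align*}
Thus \eqref{eq:SF} yields
\begin{align*}
\Psi(t)\ge\frac{cs^2\ell^{-28}}{\sqrt{\log s}}-Cs\ell^3.
\end{align*}
Since $s=\ell^{100}$, this contradicts (c) for large $s$.
\end{proof}

\subsection{Straight arcs and the scale recursion}
We fix a small $\delta>0$, then a large $A$, and then a large $K$, as specified below. An \emph{$r$-arc} is an arc that ends when it first reaches distance $r$ from its starting point. An arc whose endpoints are at distance $D$ contains $\lfloor D/r\rfloor$ disjoint $r$-arcs.

For a square $Q$ of side $Ar$, let $Q^*$ be the concentric square of side $(A+4)r$. Consider the largest number of disjoint $r$-arcs starting in $Q$, over all pairs $\ell$-admissible for $Q^*$. Let $\nu(r)$ be its expectation.

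\begin{lemma}\label{lem:recursion}
There are universal choices of $\delta,A,K$ such that, for $r\ge r_0:=\max\{s_0,\ell^{100}\}$,
\begin{align*}
\nu(Kr)\le(1-\delta^2/4)K\nu(r)+Cr^{0.99}.
\end{align*}
\end{lemma}
\begin{proof}
Put $R=Kr$ and $s=8\delta R$. We require $\delta<1/100$ and $8\delta K\ge A+4$. Let $Q$ have side $AR$, and consider disjoint $R$-arcs starting in $Q$, for a pair admissible for $Q^*$. Call an arc \emph{straight} if it stays within $\delta R$ of the segment joining its endpoints.

\medskip\noindent\emph{Arcs that are not straight.}
If such an arc runs from $x$ to $y$, it contains a point $w$ with $|xw|+|wy|\ge(1+\delta^2)R$. Indeed, the ellipse defined by the reverse inequality lies within $\delta R$ of the segment $xy$. The arc therefore contains at least $(1+\delta^2)K-2$ disjoint $r$-arcs.

All of these start within distance $R$ of $Q$. That region is covered by at most $(1+3/A)^2K^2$ squares $q$ of side $Ar$ with $q^*\subset Q^*$. So the expected maximal number of arcs that are not straight is at most
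\begin{align}\label{eq:bent}
\frac{(1+3/A)^2K^2}{(1+\delta^2)K-2}\,\nu(r)\le(1-\delta^2/2)K\nu(r),
\end{align}
once $A$ and $K$ are large in terms of $\delta$.

\medskip\noindent\emph{Straight arcs.}
Take all segments of length $R$ that start in a $\delta R$-net of $Q$ and have their direction in a $\delta$-net of the circle. There are at most $C_1A^2\delta^{-3}$ of them, where $C_1$ is an absolute constant. Each straight arc stays within $3\delta R$ of one of these segments, and its endpoints are within $2\delta R$ of those of the segment.

Fix a segment. Center $m=\lfloor1/(50\delta)\rfloor$ squares $S_1,\dots,S_m$ of side $s$ on its middle half, parallel to it and with consecutive centers $3s$ apart. Every straight arc assigned to the segment contains a lengthwise crossing of each $S_j$. Since $2S_j\subset Q^*$, the number of these arcs is at most
\begin{align*}
\min_j\varphi_1(S_j)\le s^{0.99}+\varphi_1(S_1)\prod_{j=2}^m\mathbf 1\{\varphi_1(S_j)\ge s^{0.99}\}.
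\end{align*}
The squares $2S_j$ are more than $2\ell$ apart, so the variables $\varphi_1(S_j)$ are independent.

A crossing of $S_1$ contains at least $s/(2r)$ disjoint $r$-arcs. Also, $S_1$ is covered by at most $(2s/(Ar))^2$ squares $q$ of side $Ar$ with $q^*\subset2S_1$. Hence
\begin{align*}
\E\varphi_1(S_1)\le\frac{2r}{s}\Bigl(\frac{2s}{Ar}\Bigr)^2\nu(r)=\frac{64\delta K}{A^2}\,\nu(r).
\end{align*}
By Proposition~\ref{prop:bundle}, the expected maximal number of straight arcs is at most
\begin{align*}
C_1A^2\delta^{-3}s^{0.99}+64C_1\delta^{-2}(2/3)^{m-1}K\nu(r).
\end{align*}
Choose $\delta$ so that $64C_1\delta^{-2}(2/3)^{m-1}\le\delta^2/4$. This choice does not involve $A$ or $K$. Adding \eqref{eq:bent} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
Choose $\kappa\in(0,1/100)$ with $K^{-\kappa}\ge1-\delta^2/4$. The total length of a pair of admissible matchings is at most $\ell$ times the number of points within $\ell$ of the square. Hence $\nu(r_0)\le C\ell r_0$. For $r=K^jr_0$, Lemma~\ref{lem:recursion} gives
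\begin{align*}
\nu(r)\le C\ell r_0K^{j(1-\kappa)}=C\ell r_0^\kappa r^{1-\kappa}\le C\ell^2r^{1-\kappa}.
\end{align*}
If $R\ge(A+4)r_0$, take the largest such $r$ with $(A+4)r\le R$. Then $S$ is covered by a bounded number of squares $Q$ of side $Ar$ with $Q^*\subset2S$. Every arc counted by $W_\ell(S)$ begins with an $r$-arc, so $\E W_\ell(S)\le C\nu(r)$.

If $R<(A+4)r_0$, the bound on total length gives $\E W_\ell(S)\le C\ell(R+\ell)^2/R\le C\ell^3R^{1-\kappa}$.
\end{proof}

\section{The normal approximation}\label{sec:clt}
From now on, rectangles are axis-parallel, $L$ is large, and $\alpha:=\kappa/5$. For a rectangle $Q$, write $H(Q):=H(\eta\cap Q)$, and let $\eta(Q)$ be the number of points in $Q$.

\subsection{Interaction across a curve}
We consider four configurations $\omega_{ij}$, $i,j\in\{0,1\}$, in either of two settings.
\begin{enumerate}[(A)]
\item Let $q,Q,\Lambda$ be squares with $3q\subset Q\subset\Lambda$, where $\Lambda$ has side $L$ and $q$ has side $r\ge L^{2/3}$. Let $\eta'$ be $\eta$ with its points in $q$ resampled. Put $\Gamma=\partial(2q)$ and
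\begin{align*}
\omega_{00}=\eta\cap\Lambda,\quad\omega_{10}=\eta'\cap\Lambda,\quad\omega_{01}=\eta\cap Q,\quad\omega_{11}=\eta'\cap Q.
\end{align*}
\item Let $t\ge0$, and suppose that $x-t$, $x+t$ and $y$ lie in $[L,4L]$. Put $r=L$ and
\begin{align*}
\omega_{ij}=\eta\cap\bigl([-it,\,x-t+jt]\times[0,y]\bigr),\qquad\Gamma=\{(x-t)/2\}\times[0,y].
\end{align*}
\end{enumerate}

\begin{proposition}\label{prop:screen}
In both settings,
\begin{align*}
\bigl\|H(\omega_{00})+H(\omega_{11})-H(\omega_{01})-H(\omega_{10})\bigr\|_2\le Cr^{1-\alpha}.
\end{align*}
\end{proposition}
\begin{proof}
Put $b=\log L$ and $\ell=b^{11}$. Each $\omega_{ij}$ is a Poisson process on a rectangle containing $\Gamma$. We work on the event that all four satisfy the conclusions of Lemma~\ref{lem:parity}. The complement has probability at most $4L^{-20}$, and $\|H(\omega_{ij})\|_4\le CL^3$, so its contribution is negligible. The sets
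\begin{align*}
D_1:=\omega_{00}+\omega_{10}=\omega_{01}+\omega_{11},\qquad D_2:=\omega_{00}+\omega_{01}=\omega_{10}+\omega_{11}
\end{align*}
lie on opposite sides of $\Gamma$, at distance at least $r/2$ from it.

\medskip\noindent\emph{Exchanging paths.}
Let $M$ and $M'$ be optimal for $\omega_{00}$ and $\omega_{11}$. Apart from the at most two unmatched points, the endpoints of the paths of $M\triangle M'$ are exactly the points of $D_1\cup D_2$. Let $N$ be the number of paths joining $D_1$ to $D_2$. Subdivide each of them at a point of $\Gamma$, and let $T$ be the multiset of these $N$ points.

Exchange the segments of $M$ and $M'$ along these paths from $D_1$ up to $T$, and along the whole of every other path with an endpoint in $D_1$. This gives families of segments $J,J'$ with
\begin{align*}
\len(J)+\len(J')=H(\omega_{00})+H(\omega_{11}),\qquad\partial J=\omega_{10}+T+Z,\qquad\partial J'=\omega_{01}+T+Z'.
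\end{align*}
Here $Z$ and $Z'$ are sets of unmatched points, so each has size at most two.

Project $\partial J$ onto the rectangle of $\omega_{10}$. This fixes $\omega_{10}$ and $T$, and does not increase $H$. If $N$ is odd, regard one point of $T$ as part of $Z$. Do the same for $J'$. Then \eqref{eq:join} and Lemma~\ref{lem:parity}(ii),(iii) give
\begin{align}\label{eq:glue}
H(\omega_{01})+H(\omega_{10})-H(\omega_{00})-H(\omega_{11})\le Cb^6\bigl(\sqrt{rN}+N+\sqrt L\bigr).
\end{align}

\medskip\noindent\emph{Counting paths.}
By Lemma~\ref{lem:parity}(i),(iv), a piece of $\Gamma$ of length $u\ge\ell$ meets at most $Cb^4\ell u$ edges of $M\cup M'$. In particular $N\le b^Cr$, and so $N\le b^C\sqrt{rN}$.

Cover $\Gamma$ by $O(\sqrt r)$ evenly spaced squares $S$ of side $\sqrt r$ centered on it. In setting (B), a bounded number of them lie within $2\sqrt r$ of an end of $\Gamma$. These contain at most $b^C\sqrt r$ points of $T$. For every other $S$, all four configurations agree with $\eta$ within distance $\ell$ of $2S$. The edges of $M$ and $M'$ that meet $2S$ are then $\ell$-admissible for $2S$, so $S$ contains at most $W_\ell(S)$ points of $T$. By Theorem~\ref{thm:arcs}, the expectation of $N$ on our event is at most
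\begin{align*}
b^C\sqrt r+C\sqrt r\,\ell^3r^{(1-\kappa)/2}\le b^Cr^{1-\kappa/2}.
\end{align*}
Since $\sqrt L\le r^{3/4}$, the right side of \eqref{eq:glue} has $L^2$ norm at most $b^Cr^{1-\kappa/4}\le Cr^{1-\alpha}$ on this event. Starting from optimal matchings of $\omega_{01}$ and $\omega_{10}$ gives the bound in the other direction.
\end{proof}

\subsection{The mean}
Let $\mu(x,y):=\E H([0,x]\times[0,y])$. This function is continuous, by dominated convergence.

\begin{lemma}\label{lem:mean}
There are $\beta,\gamma$ such that $\mu(L,L)=\beta L^2+\gamma L+O(L^{1-\alpha})$.
\end{lemma}
\begin{proof}
Suppose that a continuous function $f$ on a compact interval satisfies $|f(x+t)-2f(x)+f(x-t)|\le\varepsilon$ whenever these terms are defined. Then $f$ is within $\varepsilon$ of its chord. To see this, subtract the chord, let $x$ maximize $|f|$, and let $t$ be the distance from $x$ to the nearer endpoint. This gives $2|f(x)|\le\varepsilon+|f(x)|$.

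By Proposition~\ref{prop:screen} in setting (B), this applies to $\mu$ in each variable on $[L,4L]^2$, with $\varepsilon=CL^{1-\alpha}$. So $\mu$ is within $2\varepsilon$ of the bilinear interpolation of its four corner values. On the diagonal, we obtain quadratic polynomials with
\begin{align*}
|\mu(x,x)-\beta_jx^2-\gamma_jx-\zeta_j|\le C2^{j(1-\alpha)},\qquad2^j\le x\le2^{j+2}.
\end{align*}
Comparing consecutive polynomials on $[2^{j+1},2^{j+2}]$ gives
\begin{align*}
4^j|\beta_{j+1}-\beta_j|+2^j|\gamma_{j+1}-\gamma_j|+|\zeta_{j+1}-\zeta_j|\le C2^{j(1-\alpha)}.
\end{align*}
Hence $\beta_j=\beta+O(2^{-j(1+\alpha)})$, $\gamma_j=\gamma+O(2^{-j\alpha})$ and $\zeta_j=O(2^{j(1-\alpha)})$, as required.
\end{proof}

\subsection{Independent blocks and the variance}
Let $\Lambda=[0,L]^2$ be tiled by $k^2$ equal squares, called \emph{blocks}, where $k\le L^{1/8}$.

\begin{lemma}\label{lem:blocks}
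Let $\mathcal Q$ be a partition of $\Lambda$ into squares that are unions of blocks. Then
\begin{align*}
\Var(G)\le CL^{2-\alpha},\qquad\text{where }G:=H(\Lambda)-\sum_{Q\in\mathcal Q}H(Q).
\end{align*}
\end{lemma}
\begin{proof}
Divide the blocks into equal squares $q$ of side $r\in[L^{3/4},2L^{3/4}]$. Let $\Delta_q$ be the change in $G$ when the points in $q$ are resampled, and let $Q\in\mathcal Q$ contain $q$. Then $\Delta_q$ is the second difference of the four configurations of setting (A). If $3q\subset Q$, Proposition~\ref{prop:screen} gives $\|\Delta_q\|_2\le Cr^{1-\alpha}$.

There are at most $CkL/r$ other squares $q$. For these, fix $z\in\partial q$ and apply \eqref{eq:cut} to all four configurations. The terms inside and outside $q$ cancel, leaving $O(r)$. By Lemma~\ref{lem:parity}(ii), adding $z$ to an odd configuration changes its cost by $O(r)$ in $L^2$. Hence $\|\Delta_q\|_2\le Cr$. The Efron--Stein inequality yields
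\begin{align*}
\Var(G)\le\frac12\sum_q\E\Delta_q^2\le CL^2r^{-2\alpha}+CkLr\le CL^{2-\alpha}.
\end{align*}
\end{proof}

For a square $Q$ of side $R$, remove from $H(Q)$ its linear regression on the number of points:
\begin{align*}
Y(Q):=H(Q)-\E H(Q)-\lambda_R\bigl(\eta(Q)-R^2\bigr),\qquad\sigma_R:=\frac{\|Y(Q)\|_2}R.
\end{align*}
Here $\lambda_R$ is chosen so that $Y(Q)$ and $\eta(Q)$ are uncorrelated. For $R\ge2$, Lemma~\ref{lem:moments} gives
\begin{align}\label{eq:Y}
|\lambda_R|\le C\log R,\qquad\|Y(Q)\|_3\le CR\log R,\qquad\sigma_R\ge c.
\end{align}

\begin{lemma}\label{lem:sigma}
There is $\sigma>0$ such that $\sigma_L=\sigma+O(L^{-\alpha/2})$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:blocks} to the partition into blocks. The projection of $G$ onto the orthogonal complement of $1$ and $\eta(\Lambda)$ is $Y(\Lambda)-\sum_QY(Q)$. The sum has $L^2$ norm $L\sigma_{L/k}$. Thus
\begin{align*}
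|\sigma_L-\sigma_{L/k}|\le CL^{-\alpha/2},\qquad k=2,3.
\end{align*}
So $\sigma(L):=\lim_j\sigma_{2^jL}$ exists, the convergence is locally uniform, and $\sigma(L)-\sigma_L=O(L^{-\alpha/2})$. Since $\sigma_L$ is continuous in $L$, so is $\sigma(L)$. Moreover $\sigma(2L)=\sigma(3L)=\sigma(L)$. The numbers $2^i3^j$, with $i,j\in\mathbb Z$, are dense in $(0,\infty)$, so $\sigma(L)$ is constant. It is positive by \eqref{eq:Y}.
\end{proof}

\subsection{Fixing the number of points}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. Put $L=\sqrt n$ and $\P_n:=\P(\,\cdot\mid\eta(\Lambda)=n)$. Under $\P_n$, the variable $H(\Lambda)/L$ has the law of $H_n$. The symbols $\P$ and $\E$ without a subscript refer here to the Poisson law.

Take $k=\lfloor L^{1/8}\rfloor$ and $R=L/k$. Let $\Lambda_0$ be a square at a corner of $\Lambda$ that is a union of blocks and has side $a\in[L^{1-\alpha/4},2L^{1-\alpha/4}]$. Let $Q_1,\dots,Q_m$ be the other blocks, and let $\Lambda_1$ be their union. Under $\P_n$, the law of $\eta\cap\Lambda_1$ has density $f(\eta(\Lambda_1))$ with respect to the Poisson law, where
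\begin{align}\label{eq:density}
f(j):=\frac{\P(\eta(\Lambda_0)=n-j)}{\P(\eta(\Lambda)=n)}\le\frac{CL}a.
\end{align}
In the same way, the law of $\eta\cap\Lambda_0$ has density at most $C$.

\medskip\noindent\emph{Reduction to a sum.}
Let $G$ be as in Lemma~\ref{lem:blocks} for the partition $\{\Lambda_0,Q_1,\dots,Q_m\}$. Fix $z\in\partial\Lambda_0$, use the notation $\omega^\circ$ of \eqref{eq:cut}, and put
\begin{align*}
G':=H\bigl((\eta\cap\Lambda_1)^\circ\bigr)-\sum_iH(Q_i).
\end{align*}
By \eqref{eq:cut}, $|G-G'|\le Ca$ whenever $\eta(\Lambda)$ is even. Together with Lemma~\ref{lem:parity}(ii), the same inequality \eqref{eq:cut} gives $\E(G-G')^2\le Ca^2$. Hence $\E(G'-\E G)^2\le Ca^2$ by Lemma~\ref{lem:blocks}. Since $G'$ depends only on $\eta\cap\Lambda_1$, \eqref{eq:density} yields
\begin{align*}
\E_n(G-\E G)^2\le Ca^2+2\,\E_n(G'-\E G)^2\le CLa.
\end{align*}
Under $\P_n$ we have the identity
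\begin{align*}
H(\Lambda)-\mu(L,L)-\sum_iY(Q_i)=(G-\E G)+\bigl(H(\Lambda_0)-\E H(\Lambda_0)\bigr)-\lambda_R\bigl(\eta(\Lambda_0)-a^2\bigr).
\end{align*}
By Lemma~\ref{lem:moments} and \eqref{eq:Y}, the last two terms have $L^2(\P_n)$ norm at most $Ca\log L$. Using Lemma~\ref{lem:mean}, we obtain
\begin{align}\label{eq:reduction}
\Bigl\|\frac{H(\Lambda)}L-\beta L-\gamma-\frac1L\sum_iY(Q_i)\Bigr\|_{L^2(\P_n)}\le CL^{-\alpha/8}.
\end{align}

\medskip\noindent\emph{The law of the sum.}
Under $\P$, the vectors $\bigl(Y(Q_i)/(R\sigma_R),\,(\eta(Q_i)-R^2)/R\bigr)$ are independent and identically distributed. They have mean zero, identity covariance, and third absolute moment at most $C(\log L)^3$. The Berry--Esseen theorem in $\R^2$ \cite{Bentkus} says that their normalized sum and a standard Gaussian vector assign to every convex set probabilities differing by at most $C(\log L)^3/\sqrt m$. Put $T:=\sum_iY(Q_i)/(R\sigma_R\sqrt m)$. For every $t$ and every interval $I$, it follows that
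\begin{align*}
\bigl|\P(T\le t,\ \eta(\Lambda_1)\in I)-\Phi(t)\,\P(\eta(\Lambda_1)\in I)\bigr|\le\frac{C(\log L)^3}k.
\end{align*}
The function $f$ is unimodal, so each set $\{f>u\}$ is an interval. Integrating over $0\le u\le CL/a$ gives
\begin{align*}
|\P_n(T\le t)-\Phi(t)|\le\frac{CL(\log L)^3}{ak}\le CL^{-c}.
\end{align*}
Also $R\sigma_R\sqrt m/L=\sigma_R\sqrt{1-a^2/L^2}=\sigma+O(L^{-c})$ by Lemma~\ref{lem:sigma}. Now \eqref{eq:reduction}, Chebyshev's inequality and the boundedness of the normal density prove the first assertion, with an error $CL^{-c_1}$ for some $c_1>0$.

\medskip\noindent\emph{The first two moments.}
Let $V:=H_n-\beta\sqrt n-\gamma$. Since $\P(\eta(\Lambda)=n)\ge c/L$, Lemmas~\ref{lem:mean} and~\ref{lem:moments} give $\E|V|^p\le C_pL(\log L)^p$ for every $p\ge2$. For large fixed $p$, the event $|V|>L^{c_1/4}$ therefore contributes $O(1/L)$ to the first two moments. On the complement we integrate the bound on distribution functions. This gives $\E V=O(L^{-c})$ and $\E V^2=\sigma^2+O(L^{-c})$. In particular, $\beta$ is the classical positive matching constant.
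\end{proof}

\appendix
\section{Parity estimates}\label{app:parity}
The following lemma bounds the cost of parity defects uniformly over their positions, which may therefore depend on the configuration.

\begin{lemma}\label{lem:parity}
Let $L$ be large and $b=\log L$. Let $\omega$ be a Poisson process of intensity one on a rectangle $\Lambda$ with sides in $[\sqrt L,4L]$. With probability at least $1-L^{-20}$, the following hold, where $Z$ ranges over all multisets of at most three points of $\Lambda$ such that $\omega+Z$ is even.
\begin{enumerate}[(i)]
\item Every unit square contains at most $b^4$ points of $\omega$.
\item $|H(\omega+Z)-H(\omega)|\le b^6\sqrt L$.
\item Let $\Gamma\subset\Lambda$ be an axis-parallel segment or the boundary of an axis-parallel square, of length $P\ge1$. For every even multiset $T\subset\Gamma$ of size $N$,
\begin{align*}
|H(\omega+Z+T)-H(\omega+Z)|\le b^6(\sqrt{PN}+N).
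\end{align*}
\item Every edge of an optimal matching of $\omega$ has length at most $b^{11}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Tile $\Lambda$ by equal rectangular cells with sides in $[b,2b]$. The parity of a cell count is within $e^{-b^2}$ of uniform, and the count exceeds $b^3$ with probability at most $e^{-b^2}$. Up to a total variation error $CL^2e^{-b^2}$, we may thus generate $\omega$ as follows. For each cell, sample a fair bit and two configurations, which are Poisson conditioned to have at most $b^3$ points and to be even and odd, respectively. All these choices are independent, and the bit selects the configuration that is used. Then (i) holds.

A \emph{corridor} is a sequence of distinct cells $\mathcal C_1,\dots,\mathcal C_m$, with consecutive cells sharing a side, that turns at most four times. We claim that, with probability at least $1-L^{-21}$,
\begin{align}\label{eq:corridor}
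|H(\omega+Z+T)-H(\omega+Z)|\le Cb^5(\sqrt{mN}+N)
\end{align}
for every $Z$, every corridor of $m$ cells, and every even multiset $T$ of size $N$ in the corridor. Moving a point to the center of its cell changes $H$ by at most $2b$. After reduction modulo two, we may therefore assume that $Z$ and $T$ are sets of cell centers and that $N\ge2$.

Fix the corridor, $Z$ and $T$. Condition on $\omega$ outside the corridor and on its total parity inside, so that $\omega+Z$ is even. Let $\xi_i$ be the parity of the number of points in $\mathcal C_1\cup\dots\cup\mathcal C_i$. Then $\xi_1,\dots,\xi_{m-1}$ are independent fair bits. The cost $H(\omega+Z)$ is a function of these bits and of the $m$ pairs of cell configurations. Changing one of these $2m-1$ independent variables changes $\omega$ by an even set of at most $4b^3$ points in two adjacent cells. By \eqref{eq:subadd}, the cost changes by at most $Cb^4$. The bounded differences inequality shows that $H(\omega+Z)$ is within $Cb^5\sqrt{mN}$ of its conditional mean, except with probability $2e^{-Nb^2}$.

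Now add $\#\bigl(T\cap(\mathcal C_1\cup\dots\cup\mathcal C_i)\bigr)$ to $\xi_i$ modulo two, for each $i$. Since $N$ is even, the total parity is unchanged. The resulting configuration $\tilde\omega$ has the same conditional law as $\omega$, so $H(\tilde\omega+Z)$ is equally concentrated around the same mean. Moreover, $\tilde\omega$ and $\omega+T$ differ only in the $N$ cells that meet $T$, by an even set of at most $2b^3+1$ points in each. Hence
\begin{align*}
|H(\tilde\omega+Z)-H(\omega+Z+T)|\le Cb^4N.
\end{align*}
Thus \eqref{eq:corridor} fails with probability at most $4e^{-Nb^2}$. There are at most $L^C$ choices of the corridor and $Z$, and at most $(CL)^N$ choices of $T$ of size $N$. A union bound proves the claim.

The curve $\Gamma$ lies in a corridor of at most $CP$ cells, which gives (iii). Any two points $x,y$ lie in a corridor of at most $C(1+|xy|)$ cells, so
\begin{align}\label{eq:pair}
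|H(\omega+Z+x+y)-H(\omega+Z)|\le Cb^5\sqrt{1+|xy|}.
\end{align}
Fix an optimal matching of $\omega$, and let $Z_0$ consist of its unmatched point, if there is one. Then $H(\omega+Z_0)=H(\omega)$. One can pass from $Z_0$ to any $Z$ by adding at most two pairs, so \eqref{eq:pair} gives (ii). If $xy$ is an edge of the matching, then $H(\omega+Z_0+x+y)\le H(\omega+Z_0)-|xy|$. So \eqref{eq:pair} gives $|xy|\le Cb^{10}$, which proves (iv).
\end{proof}

\section{Cutting and moments}\label{app:moments}
The estimates here are standard; the moment bound follows Rhee's subdivision argument \cite{Rhee1994}. We include proofs because we allow odd configurations.

\begin{lemma}\label{lem:cut}
Let $q$ be a closed square of side $r$. If $\omega\subset q$ is even and $\omega'$ avoids the interior of $q$, then
\begin{align*}
|H(\omega+\omega')-H(\omega)-H(\omega')|\le9r.
\end{align*}
Fix $z\in\partial q$, and let $\omega^\circ$ be whichever of $\omega$ and $\omega+z$ is even. Then, for every finite $\omega\subset\R^2$,
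\begin{align}\label{eq:cut}
\bigl|H(\omega^\circ)-H(\omega\cap q)-H\bigl((\omega\setminus q)^\circ\bigr)\bigr|\le11r.
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:subadd}, $H(\omega+\omega')\le H(\omega)+H(\omega')$. For the converse, first let $\omega'$ be even, and cut an optimal matching along $\partial q$. The inner and outer parts have boundaries $\omega+T$ and $\omega'+T$ for some even $T\subset\partial q$. Since $H(T)\le4r$, we get $H(\omega)+H(\omega')\le H(\omega+\omega')+8r$.

If $\omega'$ is odd, choose $w$ with $H(\omega+\omega'+w)=H(\omega+\omega')$. Move $w$ out of the interior of $q$ at cost at most $r$, and apply the even case to $\omega'+w$.

Finally, $\omega^\circ=(\omega\cap q)^\circ+(\omega\setminus q)^\circ$, and $H((\omega\cap q)^\circ)$ is within $2r$ of $H(\omega\cap q)$. This gives \eqref{eq:cut}.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $Q$ be a square of side $R\ge2$. For every $p\ge2$ and every $\lambda\in\R$,
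\begin{align*}
\|H(Q)-\E H(Q)\|_p\le C_pR\log R,\qquad\Var\bigl(H(Q)-\lambda\eta(Q)\bigr)\ge cR^2.
\end{align*}
\end{lemma}
\begin{proof}
Apply \eqref{eq:cut} three times, with $z$ the center of a square. This shows that the cost of the square differs from the total cost of its four quarters by at most $C$ times its side. Subdivide $Q$ dyadically until the sides lie in $[1,2)$. At depth $j$ there are $4^j$ independent errors, each bounded by $C2^{-j}R$. By the Marcinkiewicz--Zygmund inequality, their centered sum has $L^p$ norm at most $C_pR$. The same holds for the centered sum of the costs of the smallest squares. Adding the $O(\log R)$ levels gives the first bound.

For the second, let $q\subset Q$ be a unit square. Consider two events of positive probability on which $\eta(q)=10^4$. On the first, the points in $q$ have diameter at most $10^{-4}$, so $H(q)\le1$. On the second, their mutual distances are at least $1/200$, so $H(q)\ge25$. Put $F:=H(Q)-\lambda\eta(Q)$. By Lemma~\ref{lem:cut}, for any fixed configuration outside $q$, every value of $F$ on the second event exceeds every value on the first by at least $25-1-18=6$. Hence $\Var(\E[F\mid\eta\cap q])\ge c$. For disjoint unit squares, these centered conditional expectations are projections of $F$ onto orthogonal subspaces. Summing over $\lfloor R\rfloor^2$ such squares finishes the proof.
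\end{proof}

\end{document}
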